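\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Contractible manifolds with nonnegative intermediate Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a complete contractible Riemannian manifold of dimension $n\geq 5$ with $\Ric_{n-3}\geq 0$ is diffeomorphic to $\mathbb{R}^n$. Nothing is assumed about volume growth, injectivity radius or upper curvature bounds. This carries a recent four-dimensional theorem of Chen and Ma to all higher dimensions, and implies that complete contractible weakly PIC1 manifolds are diffeomorphic to Euclidean space. The proof combines the heat equation, Morse theory for a Busemann function, and a Plateau problem.
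\end{abstract}

\section{Introduction}

By the soul theorem \cite{CG}, a complete contractible manifold of nonnegative sectional curvature is diffeomorphic to Euclidean space. Chen and Ma \cite{CM} asked how much of the curvature assumption is needed for this conclusion, and proved that $\Ric_2\geq0$ is enough in dimension four. In dimension $n\geq5$ their results require in addition that $R^{-(n-2)}\vol B(p,R)$ be unbounded. Here we remove this requirement, and at the same time weaken the curvature assumption.

A manifold has $\Ric_j\geq0$ if $\sum_{i=1}^j\sec(v,e_i)\geq0$ for all orthonormal vectors $v,e_1,\dots,e_j$. The condition gets weaker as $j$ increases from $1$ (sectional curvature) to $n-1$ (Ricci curvature). Weakly PIC1 manifolds, and in particular manifolds with $2$-nonnegative curvature operator, have $\Ric_2\geq0$; see \cite{T}.

The main theorem reads as follows.

\begin{thm}\label{thm1}
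Let $M$ be a complete contractible Riemannian manifold of dimension $n\geq5$ with $\Ric_{n-3}\geq0$. Then $M$ is diffeomorphic to $\mathbb{R}^n$.
\end{thm}

\noindent Earlier results of this kind are Theorems 1.1--1.3 in \cite{CM}, the theorem of He and Lee \cite{HL} on weakly PIC1 manifolds of maximal volume growth, and Liu's classification \cite{L} in dimension three. (A conjecture attributed to Schoen, see \cite{HL} and \cite{T}, says that a complete noncompact strictly PIC1 manifold is diffeomorphic to $\mathbb{R}^n$. Theorem \ref{thm1} reduces it to contractibility, which we do not prove. We also do not know whether $\Ric_{n-2}\geq0$ would suffice in Theorem \ref{thm1}.)

A one-ended manifold $M$ is simply connected at infinity if every compact set $K$ lies in a compact set $C$ such that all loops in $M\setminus C$ contract in $M\setminus K$. We deduce Theorem \ref{thm1} from a statement which uses less than contractibility.

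\begin{thm}\label{thm2}
Let $M$ be a complete noncompact simply connected manifold of dimension $n\geq5$ with $\Ric_{n-3}\geq0$ and $H_{n-2}(M;\mathbb{Z}_2)=H_{n-1}(M;\mathbb{Z}_2)=0$. Then $M$ is simply connected at infinity.
\end{thm}

\noindent (The manifolds $\mathbb{S}^{n-2}\times\mathbb{R}^2$ and $\mathbb{S}^{n-1}\times\mathbb{R}$ show that both homological assumptions are needed.)

The Morse theory of Wu \cite{Wu} and Shen \cite{Sh} needs a proper Busemann function and a strict curvature inequality. Properness can fail even when $\Ric_2>0$, by examples of Xue \cite{X}. To recover it we follow the strategy of \cite{CM}: a topological obstruction bounds the volume growth, and quadratic growth implies properness. The obstruction to simple connectivity at infinity has codimension two, so it gives quadratic growth in every dimension. Most of our work concerns the lack of strictness. We show that the critical sets which Morse theory cannot pass give rise to compact totally geodesic hypersurfaces with boundary, and that these can be discarded without changing the fundamental group of the complement.

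Section 2 contains the volume estimate. In Section 3 we study the rays issuing from the degenerate sets, and in Section 4 we construct the hypersurfaces and isolate them. The two theorems are proved in Section 5.

\section{Essential sets and volume growth}

From now on $M$ is as in Theorem \ref{thm2}, $p\in M$ is fixed, and $k=n-2$. We identify tangent spaces along a geodesic by parallel transport. Put $R_v(e,e)=\langle R(e,v)v,e\rangle$. This form has $v$ in its kernel, and any $n-3$ of its other eigenvalues have nonnegative sum. Hence
\begin{equation}\label{curv}
\tr_PR_v\geq0\ \text{ whenever }\dim P\geq k,\qquad |R_v|\leq C(n)\Ric(v,v).
\end{equation}
For a smooth function $\varphi$ let $\Lambda\varphi(x)$ be the minimum of $\tr_P\Hess\varphi$ over the $k$-planes $P\subset T_xM$. A \emph{support} of a function $u$ at $x$ is a smooth function $\ell\leq u$, defined near $x$, with $\ell(x)=u(x)$.

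We will use smoothing by Riemannian convolution (\cite{GW}, \cite{Wu}). Let $u$ be locally semiconvex, possibly depending on time. Suppose that at each point, and for each $\varepsilon>0$, it has a support with $\partial_t\ell\leq\Lambda\ell+\varepsilon$, the $2$-jets of these supports being locally bounded. Then on compact sets the convolutions $u_j\to u$ satisfy
\begin{equation}\label{smooth}
\partial_tu_j\leq\Lambda u_j+o(1).
\end{equation}
Indeed, $u_j$ is locally an average of compositions of $u$ with maps that are $C^2$-close to the identity. Each composition is semiconvex and has supports satisfying (\ref{smooth}). So for every smooth field of $k$-planes it satisfies the corresponding linear inequality almost everywhere, and hence as a distribution. Also, up to $o(1)$, $\nabla u_j$ is an average of gradients of $u$ at nearby points.

\vspace*{0.2cm}

\noindent{\bf Definition}. A compact set $K\subset M$ is \emph{essential} if for every compact $C\supset K$ some loop in $M\setminus C$ does not contract in $M\setminus K$.

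\vspace*{0.2cm}

The empty set is not essential, and a compact set containing an essential set is essential.

\begin{lem}\label{ess}
(i) An inessential compact set has an inessential compact neighborhood.

(ii) If an essential compact domain is obtained from a domain $D$ by attaching handles of index less than $k$, then $D$ is essential.
\end{lem}

\noindent{\bf Proof}. (i) Choose a compact smooth domain $C$, with $K\subset\operatorname{int}C$, such that all loops in $\partial C$ contract in $M\setminus K$. The components of $\partial C$ have finitely generated fundamental groups, so the same is true for a compact neighborhood $K'\subset\operatorname{int}C$ of $K$. A loop outside $C$ bounds a disk in $M$ transverse to $\partial C$. Replace the outermost subdisks cut off by $\partial C$ with disks in $M\setminus K'$.

(ii) By general position a disk in $M\setminus D$ can be moved off the cores of the handles, and then off the handles. \hfill$\Box$

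\vspace*{0.2cm}

The next result is a codimension two counterpart of Theorem 1.4 in \cite{CM}.

\begin{prop}\label{growth}
If $M$ contains an essential set, then $\vol B(p,R)=O(R^2)$.
\end{prop}

\noindent{\bf Proof}. Let $H_t$ be the heat kernel, and put $U(y,t)=\int H_t(y,z)e^{-d(p,z)}dz$ for $t\geq1$. We have $\int H_t(y,z)d(y,z)^2dz\leq2nt$. So on bounded time intervals $U\geq C^{-1}e^{-d(p,\cdot)}$, and $U\to0$ at infinity. The Li--Yau bound $H_t(y,z)\leq C/\vol B(z,\sqrt t)$ of \cite{LY} and the Bishop--Gromov inequality give
\begin{equation}\label{U}
U(y,t)\leq\frac{C}{\vol B(p,\sqrt t)}\int(1+d(p,z))^ne^{-d(p,z)}dz=\frac{C'}{\vol B(p,\sqrt t)}
\end{equation}
with $C'$ independent of $y$ and $t$. Set $\varphi=-\log(tU)$ and
\[
f(x,t)=\max_y\Big(\varphi(y,t)-\frac{d(x,y)^2}{4t}\Big).
\]
The maximum is attained, $f$ is locally semiconvex, and $f(\cdot,t)\geq\varphi(\cdot,t)$ has compact sublevel sets.

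Let $y$ be a maximizer for $(x,t)$, and let $\gamma:[0,1]\to M$ be a minimizing geodesic from $x$ to $y$. Varying $\gamma$ by the fields $se$, with $e$ parallel, we get
\[
|\nabla\varphi(y)|=\frac{d(x,y)}{2t},\qquad B:=\frac1{2t}\Big(\mathrm{id}-\int_0^1s^2R_{\gamma'}ds\Big)-\Hess\varphi(y)\geq0 .
\]
Let $E(\xi)$ be the integral of the squared speed of $s\mapsto\exp_{\gamma(s)}\xi$. Then
\[
\ell(\exp_x\xi,t')=\varphi(\exp_y\xi,t')-E(\xi)/4t'
\]
is a support of $f$ at $(x,t)$, and
\[
\Hess\ell=\frac1{2t}\mathrm{id}-B+\frac1{2t}\int_0^1(1-s^2)R_{\gamma'}ds .
\]
By (\ref{curv}), $\Lambda\ell\geq k/2t-\tr B\geq\Delta\varphi-1/t$. The heat equation reads $\partial_t\varphi=\Delta\varphi-|\nabla\varphi|^2-1/t$. Therefore
\[
\partial_t\ell=\partial_t\varphi+\frac{d(x,y)^2}{4t^2}=\Delta\varphi-\frac1t\leq\Lambda\ell .
\]

Let $a(t)$ be the infimum of the numbers $a$ for which $\{f(\cdot,t)\leq a\}$ is essential. We claim that $a(t)$ is nonincreasing. On a bounded time interval only a fixed compact region is involved. There we approximate $f$ by smooth functions $f_j$ satisfying (\ref{smooth}). After a $C^2$-small perturbation, $f_j(\cdot,t)$ is a Morse function for almost every $t$. The corresponding function $a_j$ is Lipschitz. Near a Morse time the critical points move smoothly, and by Lemma \ref{ess}(ii), $a_j$ is the value of $f_j$ at a critical point of index at least $k$. At such a point $\Lambda f_j<0$. So $a_j'\leq o(1)$ almost everywhere, which proves the claim.

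Now $\min f(\cdot,t)\leq a(t)\leq a(1)$, and (\ref{U}) gives $\vol B(p,\sqrt t)\leq C'e^{a(1)}t$. \hfill$\Box$

\section{Rays issuing from $k$-sets}

We call a continuous function \emph{$k$-convex} if at each point, for each $\varepsilon>0$, it has a support with $\Lambda\ell\geq-\varepsilon$. Sums of such functions are $k$-convex. They are subharmonic in the barrier sense, on $M$ and on minimal hypersurfaces. So the strong maximum principle and Hopf's lemma apply to them \cite{Ca}.

\vspace*{0.2cm}

\noindent{\bf Definition} (cf. the $(k,0)$ sets of White \cite{Wh}). A nonempty compact set $Z$ is a \emph{$k$-set} if $\Lambda\varphi(x)\leq0$ whenever $\varphi$ is smooth and $\varphi|_Z$ has a local maximum at $x$. It is \emph{irreducible} if it contains no smaller $k$-set.

\vspace*{0.2cm}

Finite unions and Hausdorff limits of $k$-sets are $k$-sets. Hence a compact set which contains a $k$-set contains a largest one, and also an irreducible one. Irreducible $k$-sets are connected. We write $N_t(Z)$ for the closed $t$-neighborhood of $Z$. The radii $t$ and $r$ below are smaller than the injectivity radius on the compact region under consideration.

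\begin{lem}\label{basic} (cf. \cite{HaL} and \cite{Wh})

(i) If a compact set $A$ contains no $k$-set, there is a smooth function $\psi$ with $\Lambda\psi>1$ on $A$.

(ii) Let $Y$ be a nonempty compact subset of a $k$-set $Z$. Suppose that $u$ is $k$-convex near $Y$, constant on $Y$, and strictly smaller at the other nearby points of $Z$. Then $Y$ contains a $k$-set. In particular, $k$-convex functions are constant on irreducible $k$-sets.

(iii) If $Z$ is a $k$-set, so is $N_t(Z)$. If $u$ is $k$-convex, so is $u^t(x)=\max_{\bar B(x,t)}u$.
\end{lem}

\noindent{\bf Proof}. (i) Otherwise the Hahn--Banach theorem gives a probability measure on the $k$-planes over $A$ which annihilates all functions $\tr_P\Hess\psi$. We check that the projection $Z$ of its support is a $k$-set. Suppose that $\varphi|_Z$ has a local maximum $0$ at $x$ and that $\Lambda\varphi(x)>0$. We may assume that the maximum is strict. For small $\delta$ take $\psi=\chi(\varphi+\delta)$ near $x$ and $\psi=0$ near the rest of $Z$, where $\chi\geq0$ is convex and vanishes exactly on $(-\infty,0]$. Then $\tr_P\Hess\psi$ has positive integral, a contradiction.

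(ii) If not, take $\psi$ from (i) for $A=Y$. For small $\varepsilon$, $(u+\varepsilon\psi)|_Z$ has a local maximum close to $Y$. A support of $u$ there contradicts the definition of a $k$-set.

(iii) Let $\varphi$ be smooth, with a local maximum on $\bar B(x,t)$ at $y$. Both assertions follow if we find a smooth map $\Theta$ near $x$ with
\begin{equation}\label{theta}
\Theta(x)=y,\qquad d(x',\Theta(x'))\leq t,\qquad\Lambda(\varphi\circ\Theta)(x)\geq\Lambda\varphi(y).
\end{equation}
If $d(x,y)<t$, use $\Theta_0(\exp_x\xi)=\exp_y\xi$. Otherwise put $D(x')=d(x',\Theta_0(x'))$. At $x$ we have $dD=0$ and $\Hess D\leq-\int R_{\gamma'}$, where $\gamma$ is the unit speed segment from $x$ to $y$. Let $\Theta(x')$ be the point at distance $t$ from $x'$ on the geodesic through $\Theta_0(x')$. Then $\Hess(\varphi\circ\Theta)=\Hess\varphi-\lambda\Hess D$, where $\lambda\geq0$ is the radial derivative of $\varphi$ at $y$. Now use (\ref{curv}). \hfill$\Box$

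\vspace*{0.2cm}

A unit vector $v$ at $x\in Z$ is a \emph{$C$-normal} of $Z$ if $\langle v,\exp_x^{-1}x'\rangle\leq Cd(x,x')^2$ for all $x'\in Z\cap B(x,1/C)$.

\begin{prop}\label{reg}
At each point of a $k$-set $Z$ the normals span at most a $2$-plane. Suppose that, for a fixed $C$, every $x\in Z$ has two independent $C$-normals, each of which is a limit of $C$-normals along every sequence in $Z$ tending to $x$. Then $Z$ is a smooth closed minimal submanifold of dimension $k$.
\end{prop}

\noindent{\bf Proof}. Given finitely many $C$-normals $v_i$ at $x$, put $\ell_i=\langle v_i,\exp_x^{-1}(\cdot)\rangle-Cd(x,\cdot)^2$. If $\varphi|_Z$ has a local maximum at $x$, so does $\varphi+\lambda^{-3/2}\sum e^{\lambda\ell_i}$. The Hessian of the added term is $\lambda^{1/2}\sum v_i\otimes v_i+O(\lambda^{-1/2})$. Letting $\lambda\to\infty$ we obtain a $k$-plane $P$, orthogonal to all $v_i$, with
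\begin{equation}\label{visc}
\tr_P\Hess\varphi(x)\leq0 .
\end{equation}
The case $\varphi=0$ gives the first assertion. Under the further hypothesis, $P=P(x)$ is the orthogonal complement of the normals, and it is continuous in $x$.

Use normal coordinates $(\xi,\eta)\in P(x)\times P(x)^\perp$. The inequalities for the normals at two points $x',x''\in Z$ give $\langle v_i,x'-x''\rangle=o(|x'-x''|)$ as $x',x''\to x$. So near $x$, $Z$ is a Lipschitz graph over a closed subset of $P(x)$. This subset contains every $a$ near $0$. Otherwise $|\xi-a|^{-q}$ would have a local maximum on $Z$, violating (\ref{visc}) for large $q$.

Restrict a smooth function $F$ to the graph, and regard it as a Lipschitz function of $\xi$. If $\zeta(\xi)$ touches it from above or below, we apply (\ref{visc}) to $F-\zeta$ or $\zeta-F$. Thus $F|_Z$ satisfies both Pucci inequalities in the viscosity sense, with bounded right hand sides. The Harnack inequality (Theorem 4.3 in \cite{CC}) applies to $-\ell_i\geq0$, which vanishes at $x$. It gives $|\langle v_i,\exp_x^{-1}x'\rangle|\leq C'd(x,x')^2$ on $Z$, locally uniformly in $x$. So $Z$ is of class $C^{1,1}$ with tangent planes $P$. By (\ref{visc}) its mean curvature vanishes almost everywhere, so it is smooth. \hfill$\Box$

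\vspace*{0.2cm}

Consider the Busemann function $b(x)=\lim_{R\to\infty}(R-d(x,\partial B(p,R)))$. It is $1$-Lipschitz. By a \emph{ray} at $x$ we mean a unit vector $v$, or its geodesic $\gamma$, with $b(\gamma(s))=b(x)+s$ for all $s\geq0$. The set $\mathcal R(x)$ of rays at $x$ is nonempty, and limits of rays are rays. A path along which a $1$-Lipschitz function increases at unit rate has no corners. So a segment along which $b$ increases at unit rate extends to a ray, and the ray at $\gamma(s)$ is unique for $s>0$. We call $x$ \emph{critical} if $0$ lies in the convex hull of $\mathcal R(x)$.

Let $\gamma$ be a ray with initial vector $v$, and let $A(s)$ be linear maps with $A(0)=\mathrm{id}$ and $A(L)=0$. Then
\begin{equation}\label{supp}
\ell(\exp_x\xi)=b(\gamma(L))-\operatorname{Length}\big(s\mapsto\exp_{\gamma(s)}A(s)\xi\big)
\end{equation}
is a support of $b$ with gradient $v$. Its Hessian is $-I(A\xi,A\xi)$, where $I$ is the index form of the normal component. Take $A=\eta_L\,\mathrm{id}$, with $\eta_L=1$ on $[0,1]$ and $\eta_L$ linear on $[1,L]$. For every $k$-plane $P$,
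\begin{equation}\label{kappa}
\tr_P\Hess\ell\geq\kappa(v,P)-\frac{k}{L-1},\qquad\kappa(v,P):=\int_0^1\tr_PR_{\gamma'}ds\geq0 .
\end{equation}
So $b$ is $k$-convex. Since $\gamma$ is minimizing, $\int_1^L\eta_L^2\Ric(\gamma',\gamma')\leq2(n-1)$ for $L\geq2$. By (\ref{curv}), these Hessians are locally bounded independently of $L$. With $L=2$ we get, locally uniformly,
\begin{equation}\label{quad}
b(x')\geq b(x)+\langle v,\exp_x^{-1}x'\rangle-Cd(x,x')^2 .
\end{equation}
In particular, rays are $C$-normals of any compact set on which $b$ is constant.

\begin{lem}\label{tg}
Let $\Sigma$ be a minimal submanifold of dimension $k$ or $k+1$ on which $b$ is constant, and let $\gamma$ be a ray at $x\in\Sigma$. Then $\langle\mathrm{II},\gamma'(0)\rangle=0$, and the parallel fields along $\gamma$ which start in $T_x\Sigma$ are Jacobi fields.
\end{lem}

\noindent{\bf Proof}. By (\ref{supp}), the form $Q(Y,Y)=I(Y,Y)-\langle\mathrm{II}(Y(0),Y(0)),\gamma'(0)\rangle$ is nonnegative on compactly supported normal fields with $Y(0)\in T_x\Sigma$. For an orthonormal basis $e_i$ of $T_x\Sigma$, (\ref{curv}) gives $\sum Q(\eta_Le_i,\eta_Le_i)\leq n/(L-1)$. By the Cauchy--Schwarz inequality, $Q(\eta_Le_i,Y)\to0$ for each $Y$. That is,
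\[
\int R_{\gamma'}(e_i,Y)\,ds+\langle\mathrm{II}(e_i,Y(0)),\gamma'(0)\rangle=0 .
\]
Both assertions follow. \hfill$\Box$

\vspace*{0.2cm}

In dimension four, a propagation of pairs of rays along totally geodesic surfaces appears in Section 8 of \cite{CM}. We need the following version.

\begin{prop}\label{two}
Let $Z$ be a $k$-set on which $b$ is constant. If some point of $Z$ has two independent rays, then $Z$ contains a closed connected totally geodesic $k$-dimensional submanifold along which $\mathcal R(x)$ varies continuously and spans the normal plane.
\end{prop}

\noindent{\bf Proof}. Let $b=c$ on $Z$, and let $v_1,\dots,v_m$ be rays at a point $x_0\in Z$. Let $Y$ be the compact set of $x\in Z$ for which $\mathcal R(x)$ contains a congruent $m$-tuple. We claim that $Y$ contains a $k$-set. If not, take $\psi$ with $\Lambda\psi>1$ near $Y$. Maximize
\[
\rho^{-1}\sum_i\big(b(\exp_x\rho Ov_i)-c\big)+\varepsilon\psi(x)
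\]
over $x\in Z$ and linear isometries $O:T_{x_0}M\to T_xM$. Each quotient $\rho^{-1}(b-c)$ is at most $1$, so at a maximizer each is at least $1-C\varepsilon$. Let $u_i$ be a ray at $y_i=\exp_x\rho Ov_i$. By (\ref{quad}) at $y_i$ we have $\langle u_i,Ov_i\rangle\geq1-C\varepsilon-C\rho$. Since limits of rays are rays, $x$ tends to $Y$ as $\varepsilon,\rho\to0$. Fix $\varepsilon$ so that $\Lambda\psi(x)>1$ for all small $\rho$.

Extend $\xi_i=Ov_i$ by radial parallel transport from $x$, and put $\Phi_i(x')=\exp_{x'}\rho\xi_i(x')$. By the Jacobi equation, at $x$,
\[
d\Phi_i=\mathrm{id}+O(\rho^2),\qquad\tr_P\nabla d\Phi_i=\rho J_P\xi_i+O(\rho^2).
\]
Here $J_P\xi=\sum_aR(\xi,e_a)e_a$ for an orthonormal basis $e_a$ of $P$. By (\ref{curv}), the symmetric operator $J_P$ is nonnegative, and $\kappa(u,P)=0$ implies $J_Pu=0$. By compactness, for each $\delta>0$ we have $|J_Pu|\leq\delta+C_\delta\kappa(u,P)$. Let $\ell_i$ be the support in (\ref{kappa}) given by $u_i$, and write $\kappa=\kappa(u_i,P)$. Then
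\[
\tr_P\Hess(\ell_i\circ\Phi_i)\geq\kappa-\frac k{L-1}-\rho(\delta+C_\delta\kappa)-C\rho^2\geq-2\delta\rho
\]
if $\rho$ is small and $L$ is then large. The function $\rho^{-1}\sum\ell_i\circ\Phi_i+\varepsilon\psi$ has a local maximum on $Z$ at $x$. For $2m\delta<\varepsilon$ this is a contradiction, and the claim is proved.

So $Z$ contains an irreducible $k$-set $S$ with two independent rays at every point. Apply the claim to $S$. Every finite configuration of rays which occurs at one point of $S$ occurs at all of them. By compactness, the sets $\mathcal R(x)$, $x\in S$, embed isometrically in one another. If $x_j\to x$ in $S$, a Hausdorff limit of $\mathcal R(x_j)$ lies in $\mathcal R(x)$ and contains an isometric copy of it. An isometric self-embedding of a compact metric space is onto, so $\mathcal R$ is continuous on $S$. Now apply Proposition \ref{reg} and Lemma \ref{tg}. \hfill$\Box$

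\vspace*{0.2cm}

We also need local branches of $b$. Let $\nu$ be a ray at $x$, extended to a continuous unit field near $x$. For a fixed small $r>0$ put
\begin{equation}\label{branch}
b_\nu(y)=\max\{b(\exp_yrv)-r:\ |v|=1,\ \langle v,\nu\rangle\geq1/2\}.
\end{equation}
This function is continuous, $b_\nu\leq b$, and $b_\nu(x)=b(x)$. Where $b_\nu=b$, the maximizers are rays.

Suppose that $v$ is a maximizer at $y$, with $(y,v)$ close to $(x,\nu)$. A ray at $\exp_yrv$ is then almost radial, and by (\ref{quad}) it is normal to $\partial B(y,r)$. So the geodesic $\gamma$ of $v$ is a ray after time $r$. A curve from $y'$ to $\gamma(L)$ which is close to $\gamma$ crosses $\partial B(y',r)$ at a point allowed in (\ref{branch}). Hence (\ref{supp}) is a support of $b_\nu$ at $y$, and (\ref{kappa}) and (\ref{quad}) hold for $b_\nu$ there. Moreover, $b_\nu(\gamma(s))\geq b_\nu(y)+s$ for small $s\geq0$.

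\section{Existence of isolating neighborhoods}

In this section we assume that the sublevel sets of $b$ are compact.

\begin{prop}\label{plateau}
Let $S\subset\{b=c\}$ be a closed connected minimal $k$-dimensional submanifold consisting of critical points. Then $S$ bounds a compact connected totally geodesic hypersurface $T\subset\{b=c\}$, and both unit normals at every point of $T$ are rays. A regular neighborhood $N$ of $T$ has connected boundary, and $\pi_1(\partial N)\to\pi_1(N)$ is an isomorphism.
\end{prop}

\noindent{\bf Proof}. \emph{Step 1. A minimizing chain.} We use flat chains modulo $2$, with the compactness, slicing and isoperimetric theorems of \cite{F}. Since $H_k(M;\mathbb{Z}_2)=0$, $S$ bounds in $\{b\leq c'\}$ for some $c'>c+1$. Let $m$ be the infimum of the masses of such fillings. By (\ref{smooth}) there are smooth functions $b_j\to b$ with $\Lambda b_j\geq-o(1)$ on $\{b\leq c'+2\}$. Let $T_j$ be a filling of least mass in the part of this set where $b_j\leq c'+1$. Its mass is at most $m$.

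Fix a small $\delta>0$, and let $\chi$ vanish on $(-\infty,c+\delta]$ and satisfy $\chi''>0$ elsewhere. The forward flow of $-\nabla\chi(b_j)$ fixes $S$ and respects the constraint. The first variation gives
\[
\int_{T_j}\chi''(b_j)|\nabla^{T_j}b_j|^2\leq-\int_{T_j}\chi'(b_j)\tr_{T_j}\Hess b_j\leq o(1).
\]
By the coarea formula, $T_j$ has a slice of mass $o(1)$ at a level between $c+2\delta$ and $c+3\delta$. Cut $T_j$ there, and fill the slice by a nearby chain of mass $o(1)$. This gives fillings of $S$ in $\{b\leq c+4\delta\}$ of mass at most $m+o(1)$. Letting $j\to\infty$ and then $\delta\to0$, we get a filling $T_*$ of mass $m$ supported in $\{b\leq c\}$. It is locally mass minimizing.

By (\ref{quad}), at a point of $T_*$ where $b=c$, every tangent cone lies in $\{\langle v,\cdot\rangle\leq0\}$ for each ray $v$. Away from $S$, such a minimizing cone is a hyperplane of multiplicity one. At a point of $S$, criticality forces the cone to lie in a hyperplane, so it is a half-hyperplane of multiplicity one. Thus the densities are $1$ and $1/2$ respectively. By Allard's interior and boundary regularity theorems \cite{A1}, \cite{A2}, $T_*$ is a smooth hypersurface with boundary $S$ near all these points.

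At the interior ones, the rays are normal to $T_*$. Let $w$ be the outward conormal along $S$. Rays at points of $S$ are normal to $S$ and satisfy $\langle v,w\rangle\geq0$. By criticality, both unit normals of $T_*$ are rays there.

\emph{Step 2. Propagation along the chain.} Let $x\in T_*$ satisfy $b(x)=c$, and suppose that a unit normal $\nu$ at $x$ is a ray. We claim that the maximizers in (\ref{branch}) tend to $\nu$ as $y\to x$ within $T_*\setminus S$. Their limits are rays, so this is clear if $x\notin S$. If $x\in S$, let $x'\in S$ be nearest to $y$, and let $t=d(y,x')$. For a maximizer $v$ at $y$, (\ref{quad}) for $b_\nu$ at $x'$ gives
\begin{equation}\label{hopf}
c-Ct^2\leq b_\nu(y)\leq c+d(\exp_yrv,x')-r\leq c-t\langle v,w\rangle+Ct^2 .
\end{equation}
So the limiting rays have $\langle v,w\rangle\leq0$, and the claim follows.

Thus $b_\nu$ is subharmonic on $T_*\setminus S$ near $x$. It is at most $c$, with equality at $x$. By the strong maximum principle, or by Hopf's lemma and (\ref{hopf}), it equals $c$ on $T_*$ near $x$. So at nearby points of $T_*$ we have $b=c$, and the normal $\nu$ is a ray.

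The set of points of $T_*$ at which $b=c$ and both normals are rays is therefore open and closed. Let $T$ be its component containing $S$. By Lemma \ref{tg}, $T$ is totally geodesic, and along the normal geodesics from $\operatorname{int}T$ the manifold $M$ is locally the product $T\times\mathbb{R}$, with $b=c+|s|$. In particular, $T$ has nonnegative Ricci curvature. Its boundary is minimal.

\emph{Step 3. Fundamental groups.} Suppose that $\pi_1(S)\to\pi_1(T)$ is not onto. The covering of $T$ corresponding to the image has disconnected boundary, with a compact component. By Kasue's theorem \cite{K}, a complete connected manifold with $\Ric\geq0$ and such a minimal boundary is isometric to the product of that component with a compact interval. So the covering is double, and $T$ is a twisted interval bundle over a closed connected totally geodesic hypersurface $S_0\subset\operatorname{int}T$. Apply Step 1 to $S_0$. The resulting conormal is orthogonal to the rays, hence tangent to $T$. It trivializes the normal bundle of $S_0$ in $T$, a contradiction.

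So the universal cover $\tilde T$ has connected boundary. The preimage of $\partial N$ in the universal cover of $N$ is the double of $\tilde T$, which is then simply connected. This proves the last assertion. \hfill$\Box$

\begin{thm}\label{isolate}
Let $K$ be a closed union of components of $\{b\leq c\}$, and let $A$ be the set of critical points in $K\cap\{b=c\}$. If $A$ contains a $k$-set, then there is a compact domain $N$ meeting $K$ such that $b>c$ on $\partial N$, $\partial N$ is connected, and $\pi_1(\partial N)\to\pi_1(N)$ is an isomorphism.
\end{thm}

\noindent{\bf Proof}. It suffices to find $S\subset A$ as in Proposition \ref{plateau} such that $b>c$ on the boundary of some regular neighborhood of its hypersurface $T$. Let $Z$ be the largest $k$-set in $A$.

Suppose first that some point of $Z$ has two independent rays. Take $S$ from Proposition \ref{two}. At each point of $S$ there are the two rays $\pm\nu$ normal to $T$, and a further ray $v$ with $\langle v,w\rangle\geq\delta>0$, where $w$ is the outward conormal. A point near $T$ has the form $\exp_x(s\nu+tw)$ with $x\in T$ and $t\geq0$, where $t=0$ unless $x\in S$. By (\ref{quad}), $b>c$ at this point unless $s=t=0$. So any small regular neighborhood will do.

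From now on we assume that the rays at every point of $Z$ form an opposite pair $\pm\nu$. They define a continuous line field, which we extend to a neighborhood of $Z$. Put $b_\pm=b_{\pm\nu}$. Near $Z$ all maximizers in (\ref{branch}) are close to $\pm\nu$. So $b_\pm$ are $k$-convex and locally $1$-Lipschitz, with supports whose unit gradients are close to $\pm\nu$. They are defined up to interchange, and $b=\max(b_+,b_-)$. The function
\[
h=b_++b_--2c
\]
is well defined and $k$-convex near $Z$, and it vanishes on $Z$.

\emph{Step 1. An alternative.} Let $Z'\subset Z$ be a $k$-set, let $t>0$ be small, and put $\mu=\max_{N_t(Z')}h$.

Suppose that $\mu=0$. By the strong maximum principle, $h=0$ near $Z'$. Then $b_+$ is harmonic with unit gradient, so its gradient is parallel by Bochner's formula. Near $Z'$, the manifold is locally a product $H\times\mathbb{R}$ with $b=c+|s|$, where the hypersurface $H=\{b=c\}$ consists of critical points. A compact subset of $H$ is a $k$-set in $H$ if and only if it is one in $M$: restrict test functions, or extend them by adding a large multiple of $s^2$. By Lemma \ref{basic}(iii), applied in $H$, a small closed neighborhood of $Z'$ in $H$ is a $k$-set. It lies in $A$, and so
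\begin{equation}\label{alt}
Z\text{ contains a neighborhood of }Z'\text{ in the hypersurface }H .
\end{equation}

Suppose that $\mu>0$. By the strong maximum principle, a maximum point $y$ has distance exactly $t$ from $Z'$. Apply Hopf's lemma on a ball $B(x,t)$ with $x\in Z'$ and $d(x,y)=t$. It shows that
\begin{equation}\label{opp}
b_+\text{ and }b_-\text{ do not have supports at }y\text{ with opposite gradients.}
\end{equation}

\emph{Step 2. Construction of $S$.} Take $Z'=Z$. If (\ref{alt}) held, $Z$ would be a closed hypersurface. Two opposite rays form a proper line which crosses it exactly once, contrary to $H_{n-1}(M;\mathbb{Z}_2)=0$. So $\mu>0$.

Let $X=\{x\in Z:h^t(x)=\mu\}$. For $x\in X$ let $y=\exp_xtu$ be a maximum point of $h$ on $\bar B(x,t)$. Since $B(y,t)$ misses $Z$, the vector $u$ is a normal of $Z$. Moreover $u\neq\pm\nu$. Indeed, if $u=\nu$, then $b_+$ has a support at $y$ with radial gradient. Every support of $h$ at $y$ has radial gradient, so the same is true for $b_-$. This contradicts (\ref{opp}).

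Let $w$ be the normalized component of $u$ orthogonal to $\nu$. The pairs $(x,w)$ obtained in this way form a compact set. As $\pm\nu$ are normals, the vectors $w$ are $C$-normals for a fixed $C$. By the first assertion of Proposition \ref{reg}, $x$ determines $w$ up to sign.

If only one sign occurs at each point, then $w$ is continuous on $X$, and $X$ contains a $k$-set by Lemma \ref{basic}. Otherwise let $X'$ be the compact set where both signs occur. Extend the line field $\pm w$ from $X$ to a neighborhood, and add the maxima of $h$ on the two half-balls $\{\exp_x\xi:|\xi|\leq t,\ \pm\langle\xi,w\rangle\geq0\}$. For $x$ near $X'$ these maxima are attained off the dividing hyperplane, so the sum is $k$-convex by (\ref{theta}). On $Z$ it is at most $2\mu$, with equality exactly on $X'$. Hence $X'$ contains a $k$-set.

In either case Proposition \ref{reg} applies to an irreducible $k$-set $S$ in $X$ or $X'$. Let $T$ be the hypersurface which Proposition \ref{plateau} gives for $S$. It lies in $A$. It is a $k$-set, being totally geodesic with minimal boundary. So $T\subset Z$.

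\emph{Step 3. A barrier beyond $S$.} Now take $Z'=T$, with $t$ arbitrarily small. At points of $S$, the set $Z$ has a normal $w\perp\nu$. This rules out (\ref{alt}), so $\mu>0$. By Lemma \ref{basic}, the maximum set of $h$ on $N_t(T)$ contains an irreducible $k$-set $Y_0$. Both $b$ and $h$ are constant on $Y_0$, and hence so is $b_*=\min(b_+,b_-)$.

Let $Y_s$ be the set of endpoints of segments of length $s$ which start in $Y_0$ and along which $b_*$ increases at unit rate. Along such a segment $h=b+b_*-2c$ does not decrease. The two branches have almost opposite gradients, so $b$ decreases. Since $b-b_*\leq2t$ on $Y_0$, we have $s\leq2t$.

Take the largest $s$ for which $Y_s$ contains a $k$-set, and let $Y\subset Y_s$ be an irreducible one. Both $b$ and $b_*$ are constant on $Y$. If they were different, $b_*$ would be $k$-convex near $Y$. For small $\sigma$, its maximum set on $N_\sigma(Y)$ would lie in $Y_{s+\sigma}$ and contain a $k$-set, contrary to the choice of $s$. Therefore
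\begin{equation}\label{ridge}
b_+=b_-=b\geq c+\mu/2\quad\text{on }Y .
\end{equation}

At $q\in Y$ the maximizers of both branches are rays. We claim that two of them are independent. If not, they are unique and opposite, and for $s=0$ this contradicts (\ref{opp}). For $s>0$, consider the segment from $y\in Y_0$ to $q$, and name the branches so that $b_*=b_-$ on it. As there are no corners, its tangent is the maximizer for $b_-$ after the initial point. By continuity it is also a maximizer at $y$. The opposite ray at $q$ runs back through $y$, where it gives a support of $b_+=b$. This again contradicts (\ref{opp}).

By Proposition \ref{two}, $Y$ is a closed connected totally geodesic submanifold of dimension $k$. The product structure found in Proposition \ref{plateau} shows that $h=0$ near $\operatorname{int}T$. Since $Y\subset N_{3t}(T)$ and $h>0$ on $Y$, the set $Y$ lies in an arbitrarily thin tube around $S$ when $t$ is small. So do its geodesics. Hence its tangent planes are close to those of $S$.

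Extend $T$ by a smooth collar $S\times[0,\delta)$, and consider the normal segments of length $2\delta$ centered on this extension. Here $\delta$ is small and independent of $t$. Along each segment one branch strictly increases and the other strictly decreases. So a segment contains at most one point with $b_+=b_-$, and such a point minimizes $b$ on it.

By (\ref{ridge}), $Y$ projects injectively into $S\times(0,\delta)$. The further projection to $S$ is a covering. Its sheets are ordered by the collar coordinate and $Y$ is connected, so the image of $Y$ is a graph over $S$. Let $N$ be the union of the segments over $T$ and over the part of the collar up to this graph. It is a regular neighborhood of $T$. On the segments over the graph, $b>c$ by (\ref{ridge}). At the ends of all the segments, $b$ is close to $c+\delta$ when $t$ is small. So $b>c$ on $\partial N$. \hfill$\Box$

\section{Proof of Theorems 1.1 and 1.2}

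\noindent{\bf Proof of Theorem 1.2}. Since $H_{n-1}(M;\mathbb{Z}_2)=0$, $M$ has one end. Suppose that it contains an essential set. By Proposition \ref{growth}, $\vol B(p,R)=O(R^2)$. Theorem 1.10 in \cite{CM} states that on a complete noncompact manifold with $\Ric\geq0$ and this volume growth, $b$ has compact sublevel sets. So Section 4 applies.

Let $c$ be the infimum of the numbers $a$ for which $\{b\leq a\}$ is essential. By Lemma \ref{ess}(i), the intersection of a chain of essential sets is essential. So $\{b\leq c\}$ is essential. By Zorn's lemma there is a set $K$ which is minimal among the essential closed unions of components of $\{b\leq c\}$. Let $A$ be the set of critical points in $K\cap\{b=c\}$.

Suppose that $A$ contains a $k$-set, and take $N$ from Theorem \ref{isolate}. Then $K\setminus N$ is a smaller closed union of components, so it is inessential. By van Kampen's theorem, a loop outside $N$ which contracts in the complement of $K\setminus N$ does so without entering $\operatorname{int}N$. Hence $K$ is inessential, a contradiction.

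So $A$ contains no $k$-set, and there is a smooth function $\psi$ with $\Lambda\psi>1$ on an open set $O\supset A$. Components and quasi-components of a compact metric space coincide. Hence $K$ lies in an open and closed subset $K'$ of $\{b\leq c\}$ whose critical points at level $c$ all belong to $O$. Choose a precompact open set $W\supset K'$ with $\overline W\cap\{b\leq c\}=K'$. For small $\delta>0$ we have $b>c+3\delta$ on $\partial W$. We may also assume that the convex hull of $\mathcal R(x)$ stays a definite distance from $0$ for $x\in\overline W\setminus O$ with $|b(x)-c|\leq3\delta$.

Put $\varphi=b_j+\varepsilon\psi$, where $\varepsilon$ is small and the convolution $b_j$ is then taken sufficiently fine. On $\overline W$ we have $|\varphi-b|<\delta/2$. The critical points of $\varphi$ in $W\cap\{|\varphi-c|\leq\delta\}$ lie in $O$, and $\Lambda\varphi>0$ there by (\ref{smooth}). After a small perturbation, $\varphi$ is a Morse function, $c\pm\delta$ are regular values, and these critical points have index less than $k$.

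The compact domain $W\cap\{\varphi\leq c+\delta\}$ contains $K$, so it is essential. By Lemma \ref{ess}(ii), so is $W\cap\{\varphi\leq c-\delta\}$. But $b\leq c-\delta/2$ on this set, which contradicts the choice of $c$. \hfill$\Box$

\vspace*{0.2cm}

\noindent{\bf Proof of Theorem 1.1}. By Theorem \ref{thm2}, $M$ is simply connected at infinity. A smooth contractible manifold of dimension $n\geq5$ with this property is diffeomorphic to $\mathbb{R}^n$, by Stallings \cite{St}; see also \cite{Si}. \hfill$\Box$

\vspace*{0.2cm}

For $n\geq5$, $\Ric_2\geq0$ implies $\Ric_{n-3}\geq0$. Adding the cases $n=3$ from \cite{L} and $n=4$ from \cite{CM}, we arrive at

\begin{thm} (cf. Theorem 1.1 in \cite{CM}, and \cite{HL})
A complete contractible manifold of any dimension $n\geq3$ with $\Ric_2\geq0$ is diffeomorphic to $\mathbb{R}^n$. This applies in particular to complete contractible manifolds which are weakly PIC1 or have $2$-nonnegative curvature operator.
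\end{thm}

\end{document}
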